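\documentclass{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}

\def\RR{{\bf R}}\def\CC{{\bf C}}\def\MM{{\bf M}}
\def\gs{{\mathcal S}}\def\cV{{\mathcal V}}\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}\def\cO{{\mathcal O}}\def\cE{{\mathcal E}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fm{{\mathfrak m}}
\def\Bord{{\sf Bord}}\def\FFT{{\sf FFT}}\def\FEmb{{\sf FEmb}}
\def\Struct{{\sf Struct}}\def\cart{{\sf Cart}}\def\Man{{\sf Man}}
\def\Art{{\sf Art}}\def\Perf{{\sf Perf}^{\rm cn}}\def\Win{{\sf Win}}
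\def\Ball{{\sf Ball}}\def\Pair{{\sf Pair}}\def\Tw{{\sf Tw}}\def\Disk{{\sf Disk}}
\def\op{{\rm op}}\def\sm{{\rm C}^\infty}\def\eps{\varepsilon}
\DeclareMathOperator{\Obs}{Obs}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\colim}{colim}

\title{Extended field theories satisfy Noether's theorem and the action principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that deformations and continuous symmetries of fully extended functorial field theories with a linear target are generated by local observables.
No Lagrangian, unitarity, conformal invariance or dualizability is assumed.
In every dimension and for every geometric structure, we construct a map from the enveloping factorization algebra of a formal family of theories to the observables, which recovers the partition functions of the family to all orders.
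For homogeneous Riemannian geometries and Fr\'echet state spaces, we deduce that every first-order deformation is the integral of a smooth invariant density and that every infinitesimal symmetry has a conserved current.
These can be supported in arbitrarily small balls, and are pointlike when evolution has dense image.
We apply this to construct stress tensors and to show that deformations of scale-invariant theories are generated by a finite-dimensional space of marginal operators.
Both principles fail for nonextended theories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two rules govern small changes of a quantum field theory given by a Lagrangian.
Schwinger's action principle says that differentiating in a coupling constant inserts a local operator,
$$\partial_s Z_s(M)=\int_M\langle O\rangle_M,$$
with the same $O$ for every spacetime~$M$.
Noether's theorem says that the generator of a continuous symmetry is the integral of a conserved current.
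Both rules are routinely applied to theories with no known Lagrangian.
The first underlies the expectation that field theories form a space whose tangent vectors are local operators (see Segal \cite{Segal} and Douglas \cite{Douglas}).
One would therefore like to derive them from a definition of field theory.

The definition of Segal \cite{Segal} and Atiyah \cite{Atiyah} does not suffice.
The Frobenius algebras $\CC[x]/(x^2-s)$, with counit $1\mapsto0$, $x\mapsto1$, define a family of two-dimensional theories whose partition function in genus~3 is~$8s$.
At $s=0$ its derivative is~8, whereas every one-point function in genus~3 vanishes.
Noether's theorem fails just as easily (Example~\ref{counter}).

Grady and Pavlov \cite{GP} proved that theories extended down to points, topological or not, form a sheaf on spacetime.
Their theorem concerns geometric structures that already vary over spacetime, and it does not mention operators.
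The purpose of this paper is to show that it nevertheless forces both rules, even though a coupling constant or a global symmetry comes with no spacetime dependence at all.

We fix a dimension $d\ge1$, a geometric structure~$\gs$, and a fully extended field theory $Z\colon\Bord_d^\gs\to T$.
We assume that the target is \emph{linear} (Definition~\ref{linear}): it admits extension of scalars to derived Artin algebras, and closed $(d-1)$-manifolds are sent to modules.
This holds for higher Morita categories and for every target whose $d$-morphisms form vector spaces.
An \emph{observable} in an $\gs$-manifold $N$ is a state on the boundary of a compact region in~$N$.
Observables form a complex $\Obs(N)$, and in a closed manifold $M$ each of them has a correlation function $\langle-\rangle_M$.
Let $\Def$ be the space of deformations of the extended theory~$Z$ over $\CC[\eps]=\CC[\eps]/\eps^2$.
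Its points are first-order deformations, its loops are infinitesimal symmetries, and its higher homotopy groups are higher-form symmetries.

\begin{theorem}
\label{main}
There is a canonical pointed map
$$\nu\colon\Def\to\Map(\Omega_c^*,\Obs),$$
where the right side is the space of natural transformations of functors on $\gs$-manifolds and open embeddings.
For a closed manifold~$M$, the element $\nu(\delta)(1)$ is the variation $\delta Z(M)$ of the partition function.
More generally, a formal family of theories through~$Z$, parametrized by a bounded below differential graded Lie algebra~$\fg$, induces a natural map
$$C_*^{\rm Lie}(\Omega_c^*(N)\otimes\fg)\to\Obs(N),$$
which recovers the partition functions of the family to all orders.
\end{theorem}

\begin{proof}
Combine Construction~\ref{nu} with Propositions \ref{open} and~\ref{allorders}.
\end{proof}

The content of Theorem~\ref{main} lies in its naturality: a single rule serves all spacetimes.
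The following consequence makes this explicit.
It applies, for example, to Riemannian metrics, conformal structures, connections, and maps to a target manifold.

\begin{theorem}[Proposition~\ref{triangulated}]
\label{discrete}
Suppose $\gs$ takes values in groupoids and includes an orientation, and the state spaces of~$Z$ are concentrated in degree~0.
For every first-order deformation~$\delta$ there is a function $O$, assigning an element of $\Obs(D_d)$ to every chain $D_0\to\cdots\to D_d$ of open embeddings of contractible $\gs$-manifolds, such that
$$\delta Z(M)=\sum\pm\langle O(D_0\to\cdots\to D_d)\rangle_M$$
for every closed $\gs$-manifold $M$ and every smooth triangulation of~$M$.
The sum runs over maximal chains of open stars, and the stars may be replaced by arbitrary isomorphic copies.
The $n$th derivative of a formal one-parameter family is given by a similar sum of observables supported in $n$ stars.
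\end{theorem}

When the geometry is modeled on a homogeneous Riemannian manifold, the sum becomes an integral.
This includes Euclidean and hyperbolic geometry in all dimensions, with or without a spin structure.
In the next two theorems $\gs$ is such a geometry, the state spaces of~$Z$ are Fr\'echet spaces (Definition~\ref{frechet}), and $r>0$ is arbitrarily small.

\begin{theorem}[Action principle; Proposition~\ref{schwinger}]
\label{action}
For every first-order deformation~$\delta$ there is a smooth invariant $d$-form $O$, valued in observables supported in balls of radius~$r$, such that
$$\delta Z(M)=\int_M\langle O\rangle_M$$
for all closed $\gs$-manifolds of injectivity radius greater than~$2r$.
On manifolds with boundary, the coupling $\eps$ can be replaced by a function $\eps\chi$ on spacetime, compatibly with gluing, and the derivative of the amplitude with respect to~$\chi$ is the insertion of~$O$.
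\end{theorem}

\begin{theorem}[Noether's theorem; Proposition~\ref{ward}]
\label{noether}
For every infinitesimal symmetry~$\delta$ there is a closed smooth invariant $(d-1)$-form $j$, valued in observables supported in balls of radius~$r$, such that
$$\delta_{Y_1}Z(W)=\int_\Sigma\langle j\rangle_W.$$
Here $W$ is a compact $\gs$-manifold with boundary $Y_0\sqcup Y_1$, the operator $\delta_{Y_1}$ is the action of~$\delta$ on the states on~$Y_1$, and $\Sigma$ is any hypersurface in the $r$-interior of~$W$ that separates $Y_0$ from~$Y_1$.
\end{theorem}

If evolution between concentric spheres has dense image, then $O$ and $j$ can be chosen pointlike and independent of~$r$ (Proposition~\ref{pointlike}).
For theories invariant under a dilation, compactness of evolution gives the same conclusion, with $O$ and $j$ in finite-dimensional spaces of operators of dimension $d$ and $d-1$ (Proposition~\ref{marginal}).
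Applied to translations, Theorem~\ref{noether} produces a stress tensor (Proposition~\ref{stress}).

We now describe the idea of the proof.
Over an ordinary ring, a coupling that is locally constant on a connected spacetime is constant.
Over a derived ring~$R$, the possible values of the coupling form a space~$A$, whose homotopy groups are those of the maximal ideal of~$R$.
Since field theories form a sheaf, every map from spacetime to~$A$ defines a theory.
If the map is trivial outside a compact set, the new theory agrees with~$Z$ there, so its amplitude on a region containing that set is an observable of~$Z$.
Letting $R$ vary gives~$\nu$.
To pass from~$\nu$ to smooth forms, we use the dependence of~$Z$ on smooth families of bordisms and an argument of van Est type.

For topological theories, the description of deformations by local operators is part of the cobordism hypothesis (Lurie \cite[Section~3.5]{LurieTFT}, Harpaz--Nuiten \cite{HarpazNuiten}), and goes back to Witten's descent equations \cite{Witten}.
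That description uses dualizability, which forces the state spaces to be finite-dimensional.
In algebraic quantum field theory, Buchholz, Doplicher and Longo \cite{BDL} obtained local generators of symmetries from the split property.
Harlow and Ooguri \cite{HarlowOoguri} suggested that the split property on all manifolds should produce currents; see also Benedetti--Casini--Mag\'an \cite{BCM}.
Theorem~\ref{noether} is a statement of this kind, with extension to points in place of the split property.
Gripaios, Randal-Williams and Tooby-Smith \cite{GRT} sketch a Noether theorem for nonextended topological theories.

The formulation of Theorem~\ref{main} is due to Costello and Gwilliam \cite{CG}.
They construct such a map for perturbative Lagrangian theories, taking as input an action of a \emph{local} Lie algebra.
In \cite{CGsurvey} they propose a conjectural nonperturbative version, in which a coupling is varied on a compact set to produce an observable; see also Gwilliam \cite{Gwilliam}.
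We use that idea.
What is new here is that the local action is derived from a global family, for theories that need not be perturbative or Lagrangian.
Feeding a derived mapping space into a field theory is an idea of To\"en and Vezzosi \cite{ToenVezzosi}, who used it in dimension one.

\begin{remark}
We do not prove the converse statement that every local operator generates a deformation, and we construct no new field theories.
Deformations and symmetries must be those of the extended theory, and Example~\ref{counter} shows that this cannot be dropped.
For inhomogeneous geometries we obtain Theorems \ref{main} and~\ref{discrete}, but not a smooth density.
We make no claim about the conjecture of Stolz and Teichner \cite{StolzTeichner} on topological modular forms, which motivated \cite{GP}.
\end{remark}

In Section~\ref{targets} we recall the locality theorem and define linear targets and observables.
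In Section~\ref{map} we construct~$\nu$ and prove Theorems \ref{main} and~\ref{discrete}.
In Section~\ref{homogeneous} we prove Theorems \ref{action} and~\ref{noether}.
Section~\ref{applications} contains applications.

\subsection*{Prerequisites}

We use the language of $\infty$-categories, and all limits and colimits are homotopy limits and colimits.
We rely on the following.
\begin{itemize}
\item The locality theorem of Grady--Pavlov \cite{GP}, recalled as Theorem~\ref{locality}. See \cite{GPbord} for a revised construction of the bordism category.
\item Sheaves of spaces and stable $\infty$-categories. See Lurie \cite{LurieHA}.
\item Formal moduli problems, in Section~\ref{higher} only. See Pridham \cite{Pridham} and Lurie \cite{LurieDAG}.
\item Calculus in Fr\'echet spaces. See Kriegl--Michor \cite{KrieglMichor}.
\end{itemize}

\section*{Table of notation}
\begin{center}
{\small
\begin{tabular}{c|c|l}
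Notation & Definition & Description\\
\hline
$|E|$, $\Perf$ & Notation~\ref{basic} & Underlying space of a complex; connective perfect complexes\\
$\Man^\gs$ & Notation~\ref{basic} & $\gs$-manifolds and open embeddings\\
$T_R$, $\cV$, $\Gamma$ & Definition~\ref{linear} & A linear target, its category of state spaces, the complex of states\\
$\Def_R$, $\Def$ & Definition~\ref{deformations} & Deformations of $Z$ over $R$ and over $\CC[\eps]$\\
$\Win^\gs$, $C(x)$, $\Obs(x)$ & Definition~\ref{window} & Windows, cochains with supports, observables\\
$\nu$ & Construction~\ref{nu} & The Noether map\\
$E_t$ & Definition~\ref{frechet} & States on the sphere of radius~$t$\\
$\cA^q_t$, $\cK_r$, $\cK_0$ & Construction~\ref{forms} & Forms valued in observables; invariant forms; pointlike forms\\
$\Pair_r$, $I_\omega$ & Definition~\ref{pairs} & Embeddings with margin~$r$; integration against~$\omega$\\
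$\Ball$ & Construction~\ref{balls} & Families of small balls\\
\end{tabular}}
\end{center}

\section{Linear targets and observables}
\label{targets}

In this section we organize the amplitudes of a theory on compact regions into a single functor.

\subsection{The locality theorem}

\begin{notation}
\label{basic}
The site $\cart$ consists of cartesian spaces and smooth maps.
Objects of $\FEmb_d$ are submersions $N\to U$ with $d$-dimensional fibers and $U\in\cart$.
Morphisms are fiberwise open embeddings over maps of bases, and covers are open covers of total spaces.
A \emph{geometric structure} is an object $\gs$ of the $\infty$-topos $\Struct_d$ of sheaves on $\FEmb_d$.
An \emph{$\gs$-manifold} is an object $N\to\RR^0$ with a map to~$\gs$.
These form an $\infty$-category $\Man^\gs$.

A \emph{smooth} symmetric monoidal $(\infty,d)$-category $T$ is a sheaf of such categories on $\cart$.
We write $T^{\rm top}$ for its $(d-1)$-fold looping at the unit, a sheaf of symmetric monoidal $\infty$-categories.

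Complexes are over~$\CC$ and cohomologically graded, and ${\sf D}(\CC)$ is their derived $\infty$-category.
The underlying space of a complex $E$ is $|E|=\Map(\CC,E)$.
We write $\Perf$ for the complexes with finite-dimensional total cohomology concentrated in degrees $\le0$.
\end{notation}

We use the bordism category without isotopies.

\begin{theorem}
\label{locality}
(Grady--Pavlov \cite[Theorems 1.0.1 and 6.0.2, Section~5]{GP}.)
The functor $\gs\mapsto\Bord_d^\gs$ from $\Struct_d$ to smooth symmetric monoidal $(\infty,d)$-categories preserves colimits.
Its value on $N\to U$ is presented, naturally, by the presheaf of sets of germs of bordisms embedded in fibers of~$N$.
In particular, $\FFT_T(\gs)=\Map(\Bord_d^\gs,T)$ is a sheaf on $\FEmb_d$ for every~$T$.
\end{theorem}

\begin{construction}
\label{regions}
A \emph{region} in $N\to U$ is a codimension~0 submanifold with boundary $W\subset N$ such that $W\to U$ is proper and $\partial W\to U$ is a submersion.
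A chain of regions $W_0\subset\cdots\subset W_n$, whose boundaries may touch, defines an embedded bordism.
In the first $d-1$ directions the cuts are empty, and in the last direction they are the~$\partial W_i$.
This is an $n$-simplex of $(\Bord_d^{N\to U})^{\rm top}(U)$ with vertices $\partial W_i$.
The construction strictly commutes with simplicial operators, base change, and open embeddings.
If $K\subset\Int W_0$ is closed in~$N$, the bordism is embedded in $N\setminus K$.

Thus a theory $Z$ on~$N$ gives a morphism $Z(W)\colon1\to Z(\partial W)$, and the object $Z(\partial W)$ depends only on the restriction of $Z$ to $N\setminus K$.
We refer to the morphism $Z(\partial W_0)\to Z(\partial W_1)$ as \emph{evolution}.
\end{construction}

\subsection{Linear targets}

Let $\Art$ be the $\infty$-category of derived Artin $\CC$-algebras, i.e., connective commutative algebras $R$ with finite-dimensional total homotopy and $\pi_0R$ local.
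Write $\fm_R$ for the fiber of $R\to\CC$.
For $P\in\Perf$ we have the trivial square-zero extension $\CC\oplus P\in\Art$.
Taking $P=\CC$ gives $\CC[\eps]$.

\begin{definition}
\label{linear}
A \emph{linear target} consists of the following data.
\begin{itemize}
\item A functor $R\mapsto T_R$ from $\Art$ to smooth symmetric monoidal $(\infty,d)$-categories. We write $T=T_\CC$.
\item A sheaf $\cV$ on $\cart$ of $\CC$-linear stable symmetric monoidal $\infty$-categories.
\item Symmetric monoidal functors $T_R^{\rm top}\to\Mod_R(\cV)$, natural in~$R$.
\end{itemize}
We omit the last functors from the notation.
For $y\in\cV(U)$ we write $\Gamma(y)\in{\sf D}(\CC)$ for the mapping complex from $1$ to~$y$.
\end{definition}

\begin{example}
Let $\cV(U)$ be a presentably symmetric monoidal derived category of sheaves of $\sm$-modules on~$U$, for instance bornological ones.
Let $T_R$ be the sheafification of the Morita $(\infty,d)$-category of ${\rm E}_{d-1}$-algebras in $\Mod_R(\cV)$ (Haugseng \cite{Haugseng}).
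This is a linear target.
A smooth one-parameter family of theories gives a theory valued in $T_{\CC[\eps]}$, by base change along the Taylor expansion $\sm(\RR)\to\CC[\eps]$.
\end{example}

\begin{example}
Suppose the $d$-morphisms of $T$ form vector spaces, compatibly with all compositions and pullbacks.
Define $T_R$ by keeping the cells of dimension less than~$d$, replacing each vector space $H$ of $d$-morphisms by $|H\otimes R|$, and sheafifying.
Take for $\cV$ the sheafified category of perfect modules over $T^{\rm top}$.
This is a linear target, in which deformations change only the amplitudes and the gluing data.
\end{example}

From now on we fix a linear target, a geometric structure~$\gs$, and a theory $Z\in\FFT_T(\gs)$.

\begin{definition}
\label{deformations}
For $X\to\gs$ and $R\in\Art$, let $\Def_R(X)$ be the fiber of $\FFT_{T_R}(X)\to\FFT_T(X)$ over the restriction of~$Z$.
It is pointed by extension of scalars along $\CC\to R$.
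By Theorem~\ref{locality}, $\Def_R$ is a sheaf of pointed spaces on $\FEmb_d/\gs$.

Set $\Def=\Def_{\CC[\eps]}(\gs)$.
A point $\delta\in\Def$ is a \emph{first-order deformation}.
We denote the deformed theory by $Z_\delta$, so that $Z_\delta(M)=Z(M)+\eps\,\delta Z(M)$ for closed~$M$.
An element $\delta\in\pi_1\Def$ is an \emph{infinitesimal symmetry}.
It acts on $Z(Y)\otimes\CC[\eps]$ by an automorphism $1+\eps\delta_Y$, for every closed hypersurface~$Y$.
\end{definition}

\subsection{Windows}

\begin{definition}
\label{window}
A \emph{window} $x=(N,K,W)$ consists of an object $N\to U$ of $\FEmb_d/\gs$, a region $W\subset N$, and a subset $K\subset\Int W$ that is closed in~$N$.
A morphism $x\to x'$ is a morphism from $N'\to U'$ to $N\to U$ over~$\gs$ such that, if $f\colon U'\to U$ is the map of bases and $N'$ is regarded as an open subset of $f^*N$, then $f^*K\subset K'$ and $f^*W\subset W'$.
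We denote the resulting $\infty$-category by $\Win^\gs$, and set
$$C(x)=C^*(N,N\setminus K;\CC),\qquad\Obs(x)=\Gamma(Z(\partial W)).$$
\end{definition}

Thus a morphism of windows changes the base, shrinks~$N$, and enlarges $K$ and~$W$.
Clearly $C$ is a covariant functor.
The next proposition shows that $\Obs$ is one too.

\begin{proposition}
\label{square}
There is a functor $\Obs\colon\Win^\gs\to{\sf D}(\CC)$ with the values above, whose structure maps are given by pullback followed by evolution.
There are commutative squares of pointed spaces
$$\xymatrix{
\Def_R(N)\ar[r]\ar[d]&\widetilde B_x(R)\ar[d]\\
\Def_R(N\setminus K)\ar[r]&B_x(R),}$$
natural in $x$ and~$R$, in which the fiber of the right map over the base point is naturally $|\Obs(x)\otimes\fm_R|$.
\end{proposition}

\begin{proof}
Let $J_x$ be the ordinary category of pairs $(f\colon V\to U,W'')$, where $V\in\cart$ and $W''\supset f^*W$ is a region in $f^*N$.
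Morphisms change the base and enlarge the region.
This category lies over $\cart^\op$ and has the initial object $({\rm id}_U,W)$.
A morphism $x\to x'$ induces a functor $J_{x'}\to J_x$, strictly compatibly with composition.

Let $\cV_x$ be the $\infty$-category of sections over $J_x$ of the cocartesian fibration classified by~$\cV$.
It is $\CC$-linear, stable, symmetric monoidal, and covariant in~$x$.
By Construction~\ref{regions}, a $T_R$-valued theory on $N\setminus K$ gives an object of $\Mod_R(\cV_x)$.
A theory on~$N$ gives, in addition, a morphism from the unit to this object.
These assignments are natural in $x$ and~$R$, because they come from strictly natural maps to the presheaves of embedded bordisms.
In particular, $Z$ gives a morphism $v_x\colon1\to y_x$ in $\cV_x$.

Define $\Obs(x)$ as the mapping complex from $1$ to~$y_x$.
It is the limit of $\Gamma(Z(\partial W''))$ over~$J_x$, hence equals the value $\Gamma(Z(\partial W))$ at the initial object.
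Let $B_x(R)$ be the space of lifts of~$y_x$ to $\Mod_R(\cV_x)$, and let $\widetilde B_x(R)$ be the space of lifts of $(y_x,v_x)$.
The fiber over the trivial lift is the fiber of $|\Obs(x)\otimes R|\to|\Obs(x)|$ over~$v_x$.
Subtracting $v_x\otimes1$ identifies it with $|\Obs(x)\otimes\fm_R|$.
\end{proof}

\section{The Noether map}
\label{map}

\subsection{Locally constant couplings}

The following proposition is the only place where Theorem~\ref{locality} is used in an essential way.

\begin{proposition}
\label{constant}
Let $A$ be a pointed space with homotopy groups in finitely many degrees.
A pointed map $A\to\Def_R(\gs)$ extends uniquely to a map of pointed sheaves on $\FEmb_d/\gs$
$$\Map(N,A)\to\Def_R(N).$$
Consequently, it induces maps $\Map((N,N\setminus K),(A,*))\to|\Obs(x)\otimes\fm_R|$, natural in the window~$x$ and in the map $A\to\Def_R(\gs)$.
\end{proposition}

\begin{proof}
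The presheaf $N\mapsto\Map(N,A)$ is a sheaf, since the homotopy type of~$N$ is the colimit of the \v Cech nerve of any open cover.
The constant presheaf with value~$A$ maps to it by an equivalence whenever $N$ is contractible.
Such $N$ form a basis of the topology, so the map is an isomorphism on homotopy sheaves.
Both sides are truncated, so $\Map(-,A)$ is the constant sheaf on~$A$.
Since $\Def_R$ is a sheaf, the first claim follows.
For the second, compose with the square of Proposition~\ref{square} and take vertical fibers.
\end{proof}

\begin{proposition}
\label{yoneda}
Let $E$ and $E'$ be complexes, with $H^iE=0$ for $i<0$.
Then $\Map(E,E')$ is equivalent to the space of natural transformations $|E\otimes P|\to|E'\otimes P|$ of functors of $P\in\Perf$.
\end{proposition}

\begin{proof}
If $E$ is the dual of $P_0\in\Perf$, then $|E\otimes P|=\Map(P_0,P)$ and the claim is the Yoneda lemma.
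A general $E$ is a filtered colimit of such complexes, and $|{-}\otimes P|$ preserves filtered colimits.
\end{proof}

\begin{construction}
\label{nu}
Let $\delta\in\Def$ and $P\in\Perf$.
A point of $|P|$ is a map $\CC\to P$.
It induces a map of algebras $\CC[\eps]\to\CC\oplus P$, along which we can push~$\delta$.
This gives pointed maps
$$|P|\to\Def_{\CC\oplus P}(\gs),$$
natural in~$P$.
We have $\Map((N,N\setminus K),(|P|,0))=|C(x)\otimes P|$.
Hence Proposition~\ref{constant} gives maps
$$|C(x)\otimes P|\to|\Obs(x)\otimes P|,$$
natural in $x$ and~$P$.
By Proposition~\ref{yoneda}, they come from a unique natural transformation $\nu(\delta)\colon C\to\Obs$ of functors on $\Win^\gs$.
Every step is functorial in~$\delta$, and the trivial deformation gives zero.
We obtain the \emph{Noether map}
$$\nu\colon\Def\to\Map(C,\Obs).$$
In particular, $\delta\in\pi_k\Def$ gives a homotopy class $\nu(\delta)\colon C[k]\to\Obs$.

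For a closed $\gs$-manifold $M$, take $x=(M,M,M)$ and $P=\CC$.
The constant map $M\to|P|$ with value~1 corresponds to the deformation $\delta$ itself.
Therefore
\begin{equation}
\label{closed}
\nu(\delta)(1)=\delta Z(M).
\end{equation}
\end{construction}

\subsection{Regions with boundary}

If $W$ has boundary, its amplitude takes values in a space that is itself being deformed.
The Noether map controls this as well.

\begin{notation}
\label{lifts}
Let $x$ be a window over $\RR^0$ and let $f\colon N\setminus K\to\{0,1\}$ be locally constant.
Write $\partial W=Y_0\sqcup Y_1$ according to the value of~$f$, and let $\partial f\in|C(x)[1]|$ be the coboundary of~$f$.
For $\delta\in\Def$, let $L_\delta(x,f)$ be the space of lifts of $Z(W)$ to a morphism
$$1\to Z(Y_0)\otimes Z_\delta(Y_1)$$
of $\CC[\eps]$-modules.
The space $|\Obs(x)|$ acts on it by adding multiples of~$\eps$.
\end{notation}

\begin{proposition}
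\label{boundary}
There is an equivalence between $L_\delta(x,f)$ and the space of null-homotopies of $\nu(\delta)(\partial f)\in|\Obs(x)[1]|$.
It is natural in $\delta$ and $(x,f)$, and compatible with the actions of $|\Obs(x)|$.
If $f$ is the restriction of the constant function 0, respectively~1, the null-homotopy of $\partial f$ given by that constant corresponds to $Z(W)$, respectively $Z_\delta(W)$.
\end{proposition}

\begin{proof}
Construction~\ref{nu} uses the squares
$$\xymatrix{
\Map(N,|P|)\ar[r]\ar[d]&\widetilde B_x(\CC\oplus P)\ar[d]\\
\Map(N\setminus K,|P|)\ar[r]&B_x(\CC\oplus P).}$$
Take $P=\CC$ and regard $f$ as a point of the lower left corner.
It defines the theory on $N\setminus K$ that equals $Z$ where $f=0$ and $Z_\delta$ where $f=1$.
Since theories are monoidal, the fiber of the right map over the image of~$f$ is $L_\delta(x,f)$.

Every functor $F$ from $\Perf$ to spaces with $F(0)=*$ has a natural map $F(\CC)\to\Omega F(\CC[1])$, induced by $\CC=0\times_{\CC[1]}0$.
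Apply this to the four corners.
The image of~$f$ becomes a loop $\gamma$ in $B_x(\CC\oplus\CC[1])$.
The space of lifts of~$\gamma$ to a loop in $\widetilde B_x(\CC\oplus\CC[1])$ is the space of null-homotopies of its image under the connecting map to the fiber $|\Obs(x)[1]|$.
By the square for $P=\CC[1]$ and the definition of~$\nu$, this image is $\nu(\delta)(\partial f)$.

We have thus constructed a natural equivariant map from $L_\delta(x,f)$ to the space of null-homotopies.
To see that it is an equivalence, note that
$$\CC[\eps]=\CC\times_{\CC\oplus\CC[1]}\CC.$$
Tensoring is exact, so any $\CC[\eps]$-module is the corresponding pullback of its three base changes.
Mapping the unit into this pullback and taking the fiber over $Z(W)$ gives the claim.

Finally, a constant function on~$N$ is a lift of~$f$ to the upper left corner, and its image is the amplitude of the corresponding theory on~$N$.
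This proves the last statement.
\end{proof}

\begin{proposition}
\label{charge}
For $\delta\in\pi_1\Def$ we have $\nu(\delta)(\partial f)=\pm\delta_{Y_1}Z(W)$ in $H^0\Obs(x)$, with a universal sign.
\end{proposition}

\begin{proof}
Compare the monodromies along the loop $\delta$ of the two spaces in Proposition~\ref{boundary}.
On lifts, the monodromy is composition with $1+\eps\delta_{Y_1}$, which adds $\eps\,\delta_{Y_1}Z(W)$.
On null-homotopies, it is concatenation with the loop $\nu(\delta)(\partial f)$.
\end{proof}

\subsection{Open manifolds}

Windows are functorial for restriction of the ambient manifold.
We now convert this into functoriality for open embeddings.
For $N\in\Man^\gs$, set
$$\Obs(N)=\colim_{W\subset N}\Gamma(Z(\partial W)),$$
where the colimit runs over the filtered poset of regions.
For closed $M$ we have $\Obs(M)=\Gamma(1)$, and $\langle-\rangle_M$ denotes the maps to $\Obs(M)$ induced by embeddings.

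\begin{proposition}
\label{open}
The Noether map induces a pointed map $\nu\colon\Def\to\Map(\Omega_c^*,\Obs)$, where both functors are defined on $\Man^\gs$.
For a window $x$ over $\RR^0$, the map of Construction~\ref{nu} is naturally the composite
$$C(x)\to\Omega_c^*(\Int W)\to\Obs(\Int W)\to\Obs(x).$$
\end{proposition}

\begin{proof}
Let $\Tw$ be the $\infty$-category of embeddings $j\colon A\to N$ of $\gs$-manifolds, where a morphism $j\to j'$ is a factorization $A\to A'\to N'\to N$ of~$j$.
Let $\Tw^+\to\Tw$ be the cocartesian fibration whose fiber over~$j$ is the filtered poset of windows $(A,K,W)$.
There is a functor
$$\Tw^+\to\Win^\gs,\qquad(j,K,W)\mapsto(N,jK,jW).$$
Pull back $\nu(\delta)$ along it and take the left Kan extension to $\Tw$, which is the fiberwise colimit.
The result is a natural transformation on $\Tw$.
Its source is $\Omega_c^*(A)$, by excision and the de Rham theorem.
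Its target is $\Obs(A)$, since embedded bordisms depend only on their germs.

The projection $\Tw\to\Man^\gs$, $j\mapsto A$, is a cartesian fibration.
Its fibers have the terminal objects ${\rm id}_A$, so they are weakly contractible.
Hence it is a localization at the morphisms in the fibers.
Both functors invert these morphisms, so the natural transformation descends uniquely to $\Man^\gs$.

For the last claim, take $j$ to be the inclusion $\Int W\to N$ and use naturality for the morphism $(N,K,W')\to x$, where $W'\subset\Int W$ is a region containing $K$ in its interior.
The poset of such $W'$ is filtered, so the choice does not matter.
\end{proof}

\subsection{Higher orders}
\label{higher}

We recall the following from Pridham \cite{Pridham} and Lurie \cite[Theorem~2.0.2]{LurieDAG}.
Sending a differential graded Lie algebra $\fh$ to the functor $\MC_\fh(R)=\Map({\mathfrak D}R,\fh)$ on $\Art$ is fully faithful and preserves limits.
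Here ${\mathfrak D}R$ is the Koszul dual of~$R$, whose Chevalley--Eilenberg chains are $C^{\rm Lie}_*({\mathfrak D}R)=R^\vee$.
Every $\fh$ is the sifted colimit of the ${\mathfrak D}R$ mapping to it, and $C^{\rm Lie}_*$ preserves sifted colimits.
Hence a map $C_*^{\rm Lie}(\fh)\to E$ is the same as a natural transformation $\MC_\fh(R)\to|E\otimes R|$.

A \emph{formal family} parametrized by~$\fg$ is a pointed natural transformation $\MC_\fg(R)\to\Def_R(\gs)$.
For example, if $\fg$ is $\CC$ placed in degree~1, then $\MC_\fg(R)=|\fm_R|$, and we speak of a formal one-parameter family~$Z_s$.

\begin{proposition}
\label{allorders}
Suppose the cohomology of $\fg$ is bounded below.
A formal family parametrized by~$\fg$ induces a natural transformation of functors on $\Man^\gs$
$$C_*^{\rm Lie}(\Omega_c^*(N)\otimes\fg)\to\Obs(N).$$
For closed $M$, its restriction along $\fg\to\Omega^*(M)\otimes\fg$ is the partition function of the family.
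\end{proposition}

\begin{proof}
The spaces $\MC_\fg(R)$ are truncated, so Proposition~\ref{constant} applies to them.
The Lie algebra $C(x)\otimes\fg$ maps to the cotensor of~$\fg$ with the pair $(N,N\setminus K)$.
We obtain maps
$$\MC_{C(x)\otimes\fg}(R)\to\Map((N,N\setminus K),(\MC_\fg(R),*))\to|\Obs(x)\otimes\fm_R|\to|\Obs(x)\otimes R|,$$
where the last map adds $Z(W)$.
They are natural in $x$ and~$R$, so they define a natural transformation $C_*^{\rm Lie}(C(x)\otimes\fg)\to\Obs(x)$.
Since $C^{\rm Lie}_*$ preserves filtered colimits, the proof of Proposition~\ref{open} applies.
For closed~$M$, constant maps $M\to\MC_\fg(R)$ give back the original family, which proves the last claim.
\end{proof}

For a one-parameter family this is a map $\Sym(\Omega^*_c(N))\to\Obs(N)$, which sends $1^n$ to $\partial_s^nZ_s(M)|_{s=0}$ when $N=M$ is closed.

\subsection{Triangulations}

Assume the hypotheses of Theorem~\ref{discrete}, so that $\Man^\gs$ is an ordinary category and $\Obs$ takes values in vector spaces.
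Let $\Disk_n$ be the category of $\gs$-manifolds $D$ equipped with an ordered cover by $n$ contractible open subsets $D^1,\ldots,D^n$, with embeddings that preserve the members of the cover.
For a closed $\gs$-manifold $M$ with a smooth triangulation, let $\Pi$ be the poset of open stars of simplices.
Its nerve is the barycentric subdivision.
Taking unions gives a functor $\Pi^n\to\Disk_n$.

\begin{proposition}
\label{triangulated}
For a formal one-parameter family $Z_s$ and $n\ge1$, there is a cocycle $O_n$ of degree $nd$ in the bar complex of $\Disk_n$ with coefficients in $\Obs$ such that
$$\partial_s^nZ_s(M)|_{s=0}=\sum_\sigma\pm\langle O_n(\sigma)\rangle_M$$
for all $M$ and~$\Pi$.
The sum runs over the fundamental cycle of the nerve of~$\Pi^n$.
The functor $\Pi^n\to\Disk_n$ may be replaced by any isomorphic functor.
For $n=1$ the same holds for every first-order deformation.
\end{proposition}

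\begin{proof}
Proposition~\ref{allorders}, or Proposition~\ref{open} for $n=1$, gives a natural map
$$\Omega_c^*(D^1)\otimes\cdots\otimes\Omega_c^*(D^n)\to\Obs(D).$$
Integration identifies the source with the constant functor $\CC[-nd]$.
The map is therefore a class in $H^{nd}(\Disk_n;\Obs)$.
Let $O_n$ represent it.

Pull $O_n$ back to $\Pi^n$ and apply $\langle-\rangle_M$.
By naturality, the resulting cocycle with constant coefficients represents the composite
$$C_*(\Pi^n)[-nd]\simeq\Bigl(\colim_{D\in\Pi}\Omega_c^*(D)\Bigr)^{\otimes n}\to\Omega^*(M)^{\otimes n}\to\Obs(M).$$
The stars form a good cover that is closed under nonempty intersections.
Hence $C_*(\Pi)[-d]\to\Omega^*(M)$ is the \v Cech--de Rham form of Poincar\'e duality, and the fundamental cycle maps to $1^{\otimes n}$, up to a sign depending only on $n$ and~$d$.
The image of $1^{\otimes n}$ is the required derivative, by \eqref{closed} or Proposition~\ref{allorders}.
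The argument uses only the cohomology class of the pullback, which is the same for isomorphic functors.
\end{proof}

\section{Homogeneous geometries}
\label{homogeneous}

We now show that $\nu(\delta)$ is given by integration against an invariant form.
We state this as Proposition~\ref{vanest}, deduce Theorems \ref{action} and~\ref{noether} from it, and then prove it.

\subsection{Forms valued in observables}

\begin{notation}
\label{geometry}
Let $G$ be a Lie group and $H$ a compact subgroup.
Suppose $\MM=G/H$ is connected of dimension~$d$, with base point~$o$ and with an invariant Riemannian metric and orientation.
The group $G$ need not act faithfully.
Let $\gs$ be the quotient of the representable sheaf $\MM\to\RR^0$ by the smooth group~$G$.
Equivalently, $\gs$ is the colimit of the simplicial object given by the submersions $G^p\times\MM\to G^p$.
An $\gs$-manifold is a manifold with a $(G,\MM)$-structure.

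The number $r>0$ will always be so small that balls of radius at most $3r$ in~$\MM$ are strongly convex.
For balls of radius at most~$r$, extending a geodesic through the centers shows that
\begin{equation}
\label{nested}
B_{\rho'}(a')\subset B_\rho(a)\quad\Longrightarrow\quad{\rm dist}(a,a')\le\rho-\rho'.
\end{equation}
\end{notation}

\begin{definition}
\label{frechet}
The theory $Z$ has \emph{Fr\'echet state spaces} if for every region $W$ in an $\gs$-manifold there is a Fr\'echet space $E$ with
$$\Gamma(Z(\partial W\times U))\simeq\sm(U;E),$$
naturally in $U\in\cart$.
We write $E_t$ for the space associated with the closed ball $\bar B_t(o)$.
\end{definition}

We assume this for the rest of the section.
A family of evolutions over~$U$ between constant families gives a map $U\times E\to E'$ that is linear in~$E$ and sends smooth plots to smooth plots.
Such a map between Fr\'echet manifolds is smooth \cite{KrieglMichor}.
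In particular, $H$ acts smoothly on~$E_t$, and evolution from a small ball to a larger region depends smoothly on the position of the ball.

\begin{construction}
\label{forms}
An $\gs$-structure on $N\to U$ determines a principal $H$-bundle on~$N$.
Let $\cE_t$ be the associated bundle with fiber~$E_t$.
Its fiber at~$p$ is the space of states on the sphere of radius~$t$ about~$p$ in a chart.
Let $\cA^q_t$ be the sheaf on $\FEmb_d/\gs$ of smooth fiberwise $q$-forms with values in~$\cE_t$.

For $t<t'$ define $\nabla\colon\cA^q_t\to\cA^{q+1}_{t'}$ as follows.
Near a point~$p$, evolution turns a section of $\cA_t^q$ into a form with values in the fixed space $\cE_{t'}(p)$.
Take the de Rham differential of this form at~$p$.

If $W$ is a region containing the relevant balls, evolution to $\partial W$ turns a section $\omega$ into a form $\langle\omega\rangle_W$ with values in the states on~$\partial W$.
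By functoriality of evolution, $\langle\nabla\omega\rangle_W=d\langle\omega\rangle_W$.
Taking for $W$ a ball about~$p$ shows that $\nabla^2=0$.

The global sections of $\cA_t^q$ over~$\gs$ are the invariant forms on~$\MM$.
We obtain complexes
$$\cK_r^q=\colim_{t<r}(\Lambda^qT_o^*\MM\otimes E_t)^H,\qquad\cK_0=\lim_{r\to0}\cK_r.$$
Elements of $\cK_0$ are called \emph{pointlike}.
Their coefficients lie in $\lim_tE_t$, the space of local operators.
\end{construction}

\begin{definition}
\label{pairs}
A ball in $\MM$ is \emph{small} if it is open of radius $\rho<r/5$.
An \emph{$r$-pair} is an embedding $A\to N$ of $\gs$-manifolds such that every embedding of a small ball $B_\rho(a)\to A$ extends to an embedding $B_{\rho+r}(a)\to N$.
Such an extension is unique.
With commutative squares as morphisms, $r$-pairs form a category $\Pair_r$.
A cocycle $\omega\in\cK_r^{d-k}$ defines a natural chain map
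$$I_\omega\colon\Omega_c^*(A)[k]\to\Obs(N),\qquad\eta\mapsto\int_A\eta\wedge\langle\omega\rangle.$$
It vanishes on forms of degree other than~$k$.

The \emph{$r$-interior} $W_r$ of a compact region $W$ is the set of centers of closed balls of radius $2r$ embedded in $\Int W$.
The inclusion $W_r\to\Int W$ is an $r$-pair.
\end{definition}

\begin{proposition}
\label{vanest}
For $k\ge0$ and $\delta\in\pi_k\Def$ there are canonical classes $[\delta]_r\in H^{d-k}(\cK_r)$, compatible with the maps $\cK_{r'}\to\cK_r$ for $r'<r$.
If $\omega$ represents $[\delta]_r$, then $I_\omega$ is homotopic, as a natural transformation on $\Pair_r$, to the composite
$$\Omega_c^*(A)[k]\xrightarrow{\nu(\delta)}\Obs(A)\to\Obs(N).$$
\end{proposition}

\begin{proof}
Combine Construction~\ref{class} with Proposition~\ref{compare}.
\end{proof}

\begin{proposition}
\label{pointlike}
If the evolution maps $E_t\to E_{t'}$ have dense image, there is one pointlike cocycle that represents $[\delta]_r$ for all~$r$.
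\end{proposition}

\begin{proof}
In each degree, the tower $\cK_r$ is pro-isomorphic to the tower of Fr\'echet spaces $(\Lambda^qT_o^*\MM\otimes E_t)^H$.
Its maps have dense image, by averaging over~$H$.
The Mittag-Leffler theorem shows that its $\lim^1$ vanishes.
So $\cK_0$ is the homotopy limit of the $\cK_r$, and the Milnor sequence shows that $H^*(\cK_0)\to\lim_rH^*(\cK_r)$ is surjective.
\end{proof}

\subsection{The action principle and the Ward identity}

Let $W$ be a region in an $\gs$-manifold.
A smooth function $\chi$ on~$W$ is \emph{admissible} if $d\chi$ has compact support in~$W_r$ and $\chi$ takes only the values 0 and~1 on~$\partial W$.
We write $\partial W=Y_0\sqcup Y_1$ accordingly.

\begin{proposition}
\label{schwinger}
Let $\delta$ be a first-order deformation and let $O\in\cK_r^d$ represent $[\delta]_r$.
For every $W$ and every admissible~$\chi$ there is a lift $Z_\delta(W;\chi)$ of $Z(W)$ to $Z(Y_0)\otimes Z_\delta(Y_1)$, with the following properties.
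\begin{enumerate}
\item $Z_\delta(W;0)=Z(W)$ and $Z_\delta(W;1)=Z_\delta(W)$.
\item For every $\psi\in\sm_c(W_r)$,
$$Z_\delta(W;\chi+\psi)=Z_\delta(W;\chi)+\eps\int\psi\,\langle O\rangle_W.$$
\item The lifts are invariant under isomorphisms of germs of $(W,\chi)$.
Suppose $W\subset W'$, and $\chi'$ extends $\chi$ by a locally constant function with values 0 and~1 on $W'\setminus\Int W$.
Then $Z_\delta(W';\chi')$ is obtained from $Z_\delta(W;\chi)$ by evolving with $Z$ where $\chi'=0$ and with $Z_\delta$ where $\chi'=1$.
\end{enumerate}
In particular, if $M$ is closed and $M_r=M$, then $\delta Z(M)=\int_M\langle O\rangle_M$.
\end{proposition}

\begin{proof}
Fix a homotopy $h$ from $\nu(\delta)$ to $I_O$ on $\Pair_r$.
Choose a window $x=(N,K,W)$ whose $K$ is so large that $\chi$ induces a locally constant function $f\colon N\setminus K\to\{0,1\}$.
We construct a null-homotopy of $\nu(\delta)(\partial f)$ by concatenating two paths.

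The function $\chi$ extends~$f$, so in the de Rham model it is a path from $\partial f$ to the cocycle $d\chi$.
By Proposition~\ref{open}, it gives a path from $\nu(\delta)(\partial f)$ to $\nu(\delta)(d\chi)$ in $|\Obs(x)[1]|$.
The homotopy~$h$, evaluated on the $r$-pair $W_r\to\Int W$, gives a path from $\nu(\delta)(d\chi)$ to $I_O(d\chi)$.
The latter is exactly zero, since $d\chi$ has degree~1.
Let $Z_\delta(W;\chi)$ be the lift that corresponds to this null-homotopy under Proposition~\ref{boundary}.

Both paths are natural under enlargement of $K$ and~$W$ and under isomorphisms.
This proves independence of~$x$ and Property~(3).
If $\chi$ is constant, the second path is constant and the first is the one in the last statement of Proposition~\ref{boundary}.
This proves~(1).

For (2), regard $\psi$ as a path from $d\chi$ to $d(\chi+\psi)$ in $|\Omega_c^*(W_r)[1]|$.
The first paths for $\chi$ and $\chi+\psi$ differ by its image under $\nu(\delta)$.
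The homotopy $h$ carries this image to the image of $\psi$ under~$I_O$, which is the loop at zero given by $\int\psi\langle O\rangle_W$.
So the two null-homotopies differ by this element, and (2) follows from the equivariance in Proposition~\ref{boundary}, up to a universal sign.
For closed $M=M_r$ we have $\delta Z(M)=I_O(1)$ by \eqref{closed}.
This proves the last claim and shows that the sign is as stated.
\end{proof}

\begin{remark}
Take $\chi$ equal to 1 on $\partial W$ and to 0 outside a collar.
Then
$$Z_\delta(W)=Z_\delta(W;\chi)+\eps\int(1-\chi)\langle O\rangle_W.$$
By Property~(3), the first term is obtained by gluing the \emph{undeformed} amplitude of the rest of~$W$ to an element that depends only on the collar and~$\chi$.
Thus $O$ accounts for the entire deformation, apart from an identification of the deformed and undeformed state spaces.
\end{remark}

\begin{proposition}
\label{ward}
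Let $\delta$ be an infinitesimal symmetry.
There is a cocycle $j\in\cK_r^{d-1}$, representing $\pm[\delta]_r$, such that
$$\delta_{Y_1}Z(W)=\int_\Sigma\langle j\rangle_W$$
whenever $\partial W=Y_0\sqcup Y_1$ and $\Sigma\subset W_r$ is a closed hypersurface that divides $W$ into a part containing $Y_0$ and a part containing~$Y_1$.
We orient $\Sigma$ as a boundary of the first part.
\end{proposition}

\begin{proof}
Let $\omega$ represent $[\delta]_r$.
Choose an admissible $\chi$ that passes from 0 to~1 in a tubular neighborhood of~$\Sigma$.
The class of $d\chi$ is $\partial f$, so Propositions \ref{charge} and~\ref{vanest} give
$$\pm\delta_{Y_1}Z(W)=\int d\chi\wedge\langle\omega\rangle_W.$$
The form $\langle\omega\rangle_W$ is closed, so the right side is its integral over~$\Sigma$.
The sign is universal, and we take $j=\pm\omega$.
\end{proof}

\subsection{Construction of the invariant form}

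\begin{construction}
\label{balls}
Let $\Ball$ be the full subcategory of $\FEmb_d/\gs$ on the projections $A\times U\to U$, where $A=B_\rho(a)$ is a small ball with its standard structure.
A morphism from $A'\times U'$ to $A\times U$ consists of a map $U'\to U$ and a smooth map $g\colon U'\to G$ with $g(u)A'\subset A$ for all~$u$.
Let $\Ball_0$ be the full subcategory where $U=\RR^0$.

With $t=r/5$, consider the concentric balls
$$K_A=\bar B_{2t-\rho}(a)\ \subset\ W_A=\bar B_{3t-\rho}(a)\ \subset\ A^\sharp=B_{4t-\rho}(a)\ \subset\ N_A=B_{r+\rho}(a).$$
By \eqref{nested}, if $A'\subset A$, then $N_{A'}\subset N_A$, whereas the first three balls grow on passing from $A$ to~$A'$.
Hence we have a functor
$$x\colon\Ball^\op\to\Win^\gs,\qquad A\times U\mapsto(N_A\times U,K_A\times U,W_A\times U).$$
The orientation identifies $C\circ x$ with the constant functor $\CC[-d]$.
Set $\cO=\Obs\circ x$.
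It is a presheaf of vector spaces on $\Ball$, by Definition~\ref{frechet}.

Choose $4t\le t_0<\cdots<t_d<r$ and let $\cA^\bullet$ be the complex of sheaves $(\cA^q_{t_q},\nabla)$.
For $p\in A$ we have $A^\sharp\subset B_{t_0}(p)$, so evolution gives a map $\cO\to\cA^0$.
Its image is killed by~$\nabla$, since evolution from $\partial W_A$ to a fixed large sphere does not depend on~$p$.
Thus we have a map of complexes of presheaves $\cO\to\cA^\bullet$.
\end{construction}

\begin{proposition}
\label{acyclic}
The map from the complex of invariant forms $(\Lambda^\bullet T_o^*\MM\otimes E_{t_\bullet})^H$ to $\lim_{\Ball^\op}\cA^\bullet$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
It suffices to treat a single sheaf $\cA=\cA_{t_q}^q$.
On the open subsets of the total space of any submersion, $\cA$ is a sheaf of modules over smooth functions.
It therefore has no higher cohomology there.

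Consider the colimit of the objects of $\Ball$ in presheaves on $\FEmb_d/\gs$.
It is contractible on every object of $\Ball$, since this is a full subcategory.
These objects form a basis of the topology, so the colimit maps to~$\gs$ by an isomorphism on homotopy sheaves.
Hence $\lim_{\Ball^\op}\cA$ computes the cohomology of $\gs$ with coefficients in~$\cA$.

By the simplicial presentation in Notation~\ref{geometry}, this is the cohomology of the complex of smooth cochains of~$G$ with values in $\cA(\MM)$.
The usual argument (Hochschild--Mostow \cite{HochschildMostow}) shows that it vanishes in positive degrees.
Explicitly, a homogeneous $p$-cochain is a smooth function $c(g_0,\ldots,g_p;g)$ with values in $\Lambda^qT_o^*\MM\otimes E_{t_q}$ that is invariant under simultaneous left translation and $H$-equivariant in~$g$.
A contracting homotopy sends it to
$$(g_1,\ldots,g_p;g)\mapsto\int_Hc(gh,g_1,\ldots,g_p;g)\,dh.$$
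In degree~0 we obtain the invariant forms.
\end{proof}

\begin{construction}
\label{class}
Let $\delta\in\pi_k\Def$.
Restricting $\nu(\delta)$ along $x$ gives a class
$$\nu^\sharp\in H^{d-k}\Bigl(\lim_{\Ball^\op}\cO\Bigr).$$
Map it to $\lim\cA^\bullet$, apply Proposition~\ref{acyclic}, and map the result to~$\cK_r$.
This defines $[\delta]_r$, up to a sign depending only on $d$ and~$k$, which is fixed in the proof of Proposition~\ref{compare}.

Two choices of the $t_q$ map to a common larger choice, so the class does not depend on them.
For $r'<r$, the category of small balls for~$r'$ is contained in that for~$r$.
The two functors to windows are connected on it by the zigzag
$$(N_A',K_A',W_A')\leftarrow(N_A,K_A',W_A')\to(N_A,K_A,W_A),$$
where primes refer to~$r'$.
The left arrow induces equivalences on $C$ and $\Obs$, and the right arrow induces an equivalence on~$C$.
By naturality of~$\nu$, the class $[\delta]_{r'}$ maps to $[\delta]_r$.
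\end{construction}

\subsection{Comparison with the Noether map}

\begin{proposition}
\label{compare}
If $\omega$ represents $[\delta]_r$, then $I_\omega$ and $\nu(\delta)$ are homotopic as natural transformations $\Omega_c^*(A)[k]\to\Obs(N)$ on $\Pair_r$.
\end{proposition}

\begin{proof}
If $\omega=\nabla\omega'$, integration against $\omega'$ is a natural null-homotopy of $I_\omega$, by Stokes' theorem.
So we may assume that $\omega$ lies in the complex of Proposition~\ref{acyclic} and represents the image of~$\nu^\sharp$.

\medskip
\noindent{\bf Step 1.} (Reduction to balls.)
Let $\Pair_r^\circ$ consist of the $r$-pairs in which $A$ is isomorphic to a small ball.
We claim that the functor $(A,N)\mapsto\Omega_c^*(A)$ is left Kan extended from $\Pair_r^\circ$.
In the comma category over $(A,N)$, the objects of the form $(A',N)$ are cofinal, since their inclusion has a left adjoint.
They form a category equivalent to the poset of small balls in~$A$.
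The balls containing any given point form a cofiltered poset.
Hence their colimit is the homotopy type of~$A$ (Lurie \cite[Theorem~A.3.1]{LurieHA}).
By Poincar\'e duality, $\colim\Omega_c^*(A')\simeq\Omega_c^*(A)$, which proves the claim.

It therefore suffices to compare the two transformations on $\Pair_r^\circ$.
There $\Omega_c^*(A)\simeq\CC[-d]$, so they are classes in $H^{d-k}(\lim\Obs(N))$.
The functor $\Ball_0\to\Pair_r^\circ$, $A\mapsto(A,N_A)$, is left adjoint to the projection $(A,N)\mapsto A$, hence initial.
Thus it suffices to compare them as transformations $\Omega_c^*(A)[k]\to\Obs(N_A)$ on $\Ball_0$.

\medskip
\noindent{\bf Step 2.} (Passage to twisted arrows.)
Let ${\sf T}$ be the category of morphisms $A'\to A$ in $\Ball_0$, where morphisms shrink $A'$ and enlarge~$A$.
The complex of natural transformations is the end
$$\lim_{\sf T}\Hom(\Omega_c^*(A'),\Obs(N_A))\simeq\lim_{\sf T}\Obs(N_A)[d].$$
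The equivalence is induced by sending $v$ to the map $\eta\mapsto v\int\eta$.
Let $\pi\colon{\sf T}\to\Ball^\op$ send $A'\to A$ to~$A'$.

\medskip
\noindent{\bf Step 3.} (The class of the Noether map.)
There are embeddings
$$A\to(A')^\sharp\to N_A,$$
natural on~${\sf T}$, and the first induces an equivalence on $\Omega_c^*$.
By naturality, $\nu(\delta)$ on~$A$ may therefore be computed on $(A')^\sharp$.
The window $x(A')$ lifts to the object $((A')^\sharp\to N_{A'},K_{A'},W_{A'})$ of the category $\Tw^+$ in the proof of Proposition~\ref{open}, naturally in~$A'$.
Consequently, the class of $\nu(\delta)$ in the end is the image of $\pi^*\nu^\sharp$ under evolution $\cO(A')\to\Obs(N_A)$.

\medskip
\noindent{\bf Step 4.} (The class of the integral.)
Integration over $A'$ defines, with the Koszul signs, a chain map
$$\cA^\bullet(A')\to\Hom(\Omega_c^*(A'),\Obs(N_A))[-d],$$
natural on~${\sf T}$.
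By definition, the class of $I_\omega$ in the end is the image of $\pi^*\omega$ under this map.
On the other hand, the composite of this map with $\cO(A')\to\cA^0(A')$ sends $v$ to $\eta\mapsto v\int\eta$, with $v$ evolved into~$N_A$.
By Step~3, it carries $\pi^*\nu^\sharp$ to the class of $\nu(\delta)$.

Since $\omega$ and $\nu^\sharp$ have the same class in $\lim_{\Ball^\op}\cA^\bullet$, the two classes agree, up to a sign depending only on $d$ and~$k$.
We absorb this sign into the definition of $[\delta]_r$.
\end{proof}

\section{Applications}
\label{applications}

Throughout this section, $Z$ has Fr\'echet state spaces.

\subsection{Marginal operators}

Let $\MM=\RR^d$ and $G=\RR^d\rtimes H$, and fix $0<\lambda<1$.
Call $Z$ \emph{scale-invariant} if it is pulled back from the geometric structure obtained by adjoining the dilation $p\mapsto\lambda p$ to~$G$.
Call $\delta\in\pi_k\Def$ scale-invariant if it is pulled back from that structure as well.

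The dilation gives isomorphisms $E_t\to E_{\lambda t}$.
Composing with evolution gives an operator on~$E_t$, whose eigenvalue on an operator of scaling dimension $\Delta$ is~$\lambda^\Delta$.
We assume that it is compact.
This is a weak form of the usual requirement that an annulus acts by a trace class operator.

\begin{proposition}
\label{marginal}
Under these assumptions, for each $k$ there is a finite-dimensional space of pointlike $(d-k)$-forms, depending only on~$Z$, with the following property.
For every scale-invariant $\delta\in\pi_k\Def$ it contains a cocycle representing $[\delta]_r$ for all~$r$.
The coefficients of these forms lie in the generalized eigenspace of the dilation with eigenvalue $\lambda^{d-k}$.
\end{proposition}

\begin{proof}
Pushing forward along the dilation gives isomorphisms of complexes $S\colon\cK_r\to\cK_{\lambda r}$.
On $q$-forms, $S$ is $\lambda^{-q}$ times the map on coefficients.
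Let $L$ be the composite of $S$ with $\cK_{\lambda r}\to\cK_r$.
The construction of $[\delta]_r$ is natural, so scale invariance gives $S[\delta]_r=[\delta]_{\lambda r}$.
By compatibility, $L[\delta]_r=[\delta]_r$.

Choose a representative $\omega$ and write $L\omega-\omega=\nabla\omega'$.
If the radii $t_q<r$ are large enough, this equation holds in the complex of Fr\'echet spaces $F^q=(\Lambda^q(\RR^d)^*\otimes E_{t_q})^H$.
On this complex, $L$ is a compact chain map.
By the Riesz theory of compact operators on locally convex spaces (Williamson \cite{Williamson}), for large $n$ we have
$$F=\ker(L-1)^n\oplus{\rm im}(L-1)^n.$$
The first summand is finite-dimensional, and $L-1$ is invertible on the second.
Both are subcomplexes.
The component of $\omega$ in the second summand is therefore exact, and we may assume that $\omega$ lies in the first.

There $L$ is invertible.
The forms $S^mL^{-m}\omega\in\cK_{\lambda^mr}$ are compatible under evolution and represent $[\delta]_{\lambda^mr}$.
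They define a pointlike cocycle that is killed by a power of $S-1$.

It remains to see that the space $X$ of pointlike $(d-k)$-forms killed by a power of $S-1$ is finite-dimensional.
It maps to the generalized 1-eigenspace of $L$ on $F^{d-k}$, which is finite-dimensional.
The kernel of this map is preserved by~$S$, and $S$ is locally unipotent on it, so $S$ maps the kernel onto itself.
Applying $S^m$ shows that elements of the kernel vanish at radius $\lambda^mt_{d-k}$ for all~$m$.
Hence the kernel is zero.
\end{proof}

For $k=0$, together with Proposition~\ref{schwinger}, this says that scale-invariant deformations are generated by marginal operators.
If there are none, we may take $O=0$.
Then $Z_\delta(W;\chi)$ depends only on the boundary values of~$\chi$, and all partition functions of closed flat manifolds are stationary.
For $k=1$, it says that scale-invariant symmetries are generated by finitely many currents of dimension $d-1$.

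\subsection{Stress tensors}

To regard an infinitesimal translation as a symmetry, we need families over $D={\rm Spec}\,\RR[\eps]$.
Grady and Pavlov \cite[Section~2.1]{GP} allow $\cart$ to be replaced by the Dubuc site, which contains the objects $U\times D$.
Cuts are then subsets of the reduced manifold.

Let $G=\MM=\RR^d$, so that an $\gs$-structure is a fiberwise commuting frame.
Every Euclidean theory can be pulled back to this structure.
Suppose $Z$ is the restriction of a theory over the Dubuc site with target~$\widetilde T$.
Suppose also that we are given a map $\widetilde T(-\times D)\to T_{\CC[\eps]}$, compatible with the maps to and from $T=\widetilde T|_\cart$.

\begin{proposition}
\label{stress}
Each $\xi\in\RR^d$ defines an infinitesimal symmetry $\delta_\xi$ of~$Z$, which acts on state spaces by infinitesimal translation.
Consequently, there are conserved currents $\Theta_1,\ldots,\Theta_d\in\cK_r^{d-1}$ whose integrals generate the coordinate translations, in the sense of Proposition~\ref{ward}.
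They are pointlike under the hypothesis of Proposition~\ref{pointlike}.
\end{proposition}

\begin{proof}
On a family of bordisms over~$U$, the frame turns $\xi$ into a vector field.
After base change to $U\times D$, the map $\exp(\eps\xi)$ is a fiberwise diffeomorphism.
It preserves the frame, since the frame commutes with~$\xi$.
It is the identity on the reduced manifold, so it preserves all cuts.
It commutes with frame-preserving embeddings and with base change.

Thus it is an automorphism of the map $\Bord_d^\gs(-)\to\Bord_d^\gs(-\times D)$, trivial modulo~$\eps$.
Composing with the theory and with the map to $T_{\CC[\eps]}$ gives $\delta_\xi\in\pi_1\Def$.
Now apply Propositions \ref{ward} and~\ref{pointlike}.
\end{proof}

\subsection{Obstructions to extending to points}

Read contrapositively, Theorems \ref{action} and~\ref{noether} are obstructions that hold for all linear targets at once.

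\begin{example}
\label{counter}
Let $\cV$ be the derived category of sheaves of $\sm$-modules.
A commutative Frobenius algebra $A$ defines a nonextended two-dimensional theory, which we pull back to any oriented geometry.
Any extension of it to points has Fr\'echet state spaces, with $E_t=A$ and trivial action of~$H$.

First take the family $\CC[x]/(x^2-s)$ from the introduction, with counit~$\theta$, and hyperbolic geometry.
The handle element is $2x$.
On a surface of genus~3, the partition function is $\theta(8x^3)=8s$, and the one-point function of $a$ is $\theta(8x^3a)$.
The latter vanishes at $s=0$.
By Proposition~\ref{schwinger}, the first-order part of this family at $s=0$ is not induced by a deformation of an extended theory in any linear target with this~$\cV$.

Next take $A=\CC1\oplus\CC^2\oplus\CC w$, where $mm'=(m,m')w$ for $m,m'\in\CC^2$, the element $w$ annihilates $\CC^2\oplus\CC w$, and the counit is the coefficient of~$w$.
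Rotations of $\CC^2$ are symmetries of the nonextended theory.
For Euclidean geometry, $\cK_r^1=((\RR^2)^*\otimes A)^{{\rm SO}(2)}=0$, so every current vanishes.
But the generator of rotations, acting on one boundary circle, does not annihilate the amplitude of an annulus, which is the nondegenerate copairing.
By Proposition~\ref{ward}, this symmetry is not induced by a symmetry of an extended theory in any linear target with this~$\cV$.
\end{example}

\begin{thebibliography}{9999.m}

\bibitem[1954]{Williamson}
J.~H.~Williamson.
Compact linear operators in linear topological spaces.
Journal of the London Mathematical Society 29 (1954).

\bibitem[1962]{HochschildMostow}
Gerhard Hochschild, George~D.~Mostow.
Cohomology of Lie groups.
Illinois Journal of Mathematics 6 (1962).

\bibitem[1986]{BDL}
Detlev Buchholz, Sergio Doplicher, Roberto Longo.
On Noether's theorem in quantum field theory.
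Annals of Physics 170 (1986), 1--17.

\bibitem[1988.a]{Atiyah}
Michael Atiyah.
Topological quantum field theories.
Publications Math\'ematiques de l'IH\'ES 68 (1988), 175--186.

\bibitem[1988.b]{Witten}
Edward Witten.
Topological quantum field theory.
Communications in Mathematical Physics 117 (1988), 353--386.

\bibitem[1997]{KrieglMichor}
Andreas Kriegl, Peter~W.~Michor.
The Convenient Setting of Global Analysis.
Mathematical Surveys and Monographs 53 (1997).

\bibitem[2004]{Segal}
Graeme Segal.
The definition of conformal field theory.
London Mathematical Society Lecture Note Series 308 (2004), 421--577.

\bibitem[2009]{LurieTFT}
Jacob Lurie.
On the classification of topological field theories.
Current Developments in Mathematics 2008, 129--280.
arXiv:0905.0465.

\bibitem[2010.a]{Pridham}
Jonathan~P.~Pridham.
Unifying derived deformation theories.
Advances in Mathematics 224 (2010).

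\bibitem[2010.b]{Douglas}
Michael~R.~Douglas.
Spaces of quantum field theories.
arXiv:1005.2779.

\bibitem[2011.a]{StolzTeichner}
Stephan Stolz, Peter Teichner.
Supersymmetric field theories and generalized cohomology.
Proceedings of Symposia in Pure Mathematics 83 (2011), 279--340.
arXiv:1108.0189.

\bibitem[2011.b]{LurieDAG}
Jacob Lurie.
Derived algebraic geometry X: formal moduli problems.
Preprint, 2011.

\bibitem[2015]{ToenVezzosi}
Bertrand To\"en, Gabriele Vezzosi.
Caract\`eres de Chern, traces \'equivariantes et g\'eom\'etrie alg\'ebrique d\'eriv\'ee.
Selecta Mathematica 21 (2015).

\bibitem[2017.a]{Haugseng}
Rune Haugseng.
The higher Morita category of ${\rm E}_n$-algebras.
Geometry \& Topology 21 (2017).

\bibitem[2017.b]{LurieHA}
Jacob Lurie.
Higher Algebra.
September 18, 2017.

\bibitem[2018]{HarlowOoguri}
Daniel Harlow, Hirosi Ooguri.
Symmetries in quantum field theory and quantum gravity.
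arXiv:1810.05338.

\bibitem[2020]{GP}
Daniel Grady, Dmitri Pavlov.
Extended field theories are local and have classifying spaces.
arXiv:2011.01208.

\bibitem[2021]{CG}
Kevin Costello, Owen Gwilliam.
Factorization Algebras in Quantum Field Theory, Volume 2.
Cambridge University Press, 2021.

\bibitem[2022.a]{BCM}
Valentin Benedetti, Horacio Casini, Javier~M.~Mag\'an.
Generalized symmetries and Noether's theorem in QFT.
arXiv:2205.03412.

\bibitem[2022.b]{GRT}
Ben Gripaios, Oscar Randal-Williams, Joseph Tooby-Smith.
Generalized symmetries of topological field theories.
arXiv:2209.13524.

\bibitem[2023]{CGsurvey}
Kevin Costello, Owen Gwilliam.
Factorization algebra.
arXiv:2310.06137.

\bibitem[2024]{HarpazNuiten}
Yonatan Harpaz, Joost Nuiten.
On the infinitesimal tangle hypothesis.
Preprint, 2024.

\bibitem[2025]{Gwilliam}
Owen Gwilliam.
Remarks on the locality of generalized global symmetries.
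Preprint, 2025.

\bibitem[2026]{GPbord}
Daniel Grady, Dmitri Pavlov.
Higher categories of bordisms with geometric structures.
arXiv:2605.03453.

\end{thebibliography}
\end{document}
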